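\documentclass[twocolumn,amsmath,amssymb]{revtex4}
\begin{document}
\title{Small-Worlds, Mazes and Harmonic Means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponent of the Small-World effect in Random Walk mazes when distances are averaged harmonically. For a non-reversing walk of $N$ steps with turning probability $p$, the harmonic mean of the solution length is proved to be $p^{-1/2}N^{1/2}$, up to a factor $\exp(C\sqrt{\log pN})$ and uniformly in $p$. The same law holds for the connectivity length of a single typical maze. The proof rests on a rewiring inequality for the excursions of the walk. The exponent of the arithmetic mean remains open.
\end{abstract}
\maketitle

In a Small-World (SW) graph a few shortcuts bring distant nodes close together \cite{WS}. Two averages are used to measure this effect. One is the arithmetic mean of the minimal distance. The other is its harmonic mean, the connectivity length, whose inverse is the efficiency of the network \cite{ML}.

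Luque and Miramontes \cite{LM} obtained such graphs from planar Random Walks (RW), reading the trajectory as a maze. From simulations and an analogy with self-avoiding walks they proposed the solution length $L\sim p^{-1/3}N^{2/3}$. For the simple RW the problem was studied in \cite{BL}. There the displacement bounds the exponent of $N$ below by $1/2$, and loop erasure bounds it above by $5/8$ \cite{Ken}. B\"aumler and Hutchcroft \cite{BH} proved that the exponent exists for a discretized Brownian path (see also \cite{Shi} for three dimensions), and they record the conjecture that it equals $1/2$ in the plane. Simulations support this value \cite{ZDH}. Almost linear distances are known for level sets of the Gaussian free field and for the critical loop soup \cite{DL,DW}, but those proofs use a Gaussian structure that a single RW lacks.

In this paper we prove that the exponent is exactly $1/2$ for harmonic means. The walk $X_0=0,X_1,\dots,X_N$ on $\mathbb Z^2$ goes straight with probability $1-p$ and turns to each side with probability $p/2$, where $0<p\le2/3$. We connect $i\to j+1$ whenever $X_i=X_j$, with no order imposed on $i$ and $j$. A solver may therefore follow any drawn edge in a direction in which it was drawn. Let $d$ be the resulting distance between sites, $L=d(X_0,X_N)$, and $x=pN$. The results also hold if directions are ignored. Nothing is claimed for the variant in which only $j\ge i$ is allowed.

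Below, $c$ and $C$ are positive constants independent of $p$ and $N$. We show that for all sufficiently large $x$
\begin{equation}\label{tail}
P\bigl(L\le p^{-1/2}N^{1/2}\bigr)\ge e^{-C\sqrt{\log x}},
\end{equation}
and that for every $0<q<2$
\begin{equation}\label{mom}
c_q\,x^{1/2}\le\bigl\langle(1+pL)^{-q}\bigr\rangle^{-1/q}\le x^{1/2}e^{C_q\sqrt{\log x}}.
\end{equation}
The added $1$ cuts off distances below the persistence length $1/p$. For a single maze define the efficiency $\mathcal E=N^{-2}\sum_{i,j=1}^N[1+p\,d(X_i,X_j)]^{-1}$. With probability tending to one as $x\to\infty$,
\begin{equation}\label{eff}
x^{-1/2}e^{-C\sqrt{\log x}}\le\mathcal E\le x^{-1/2}\log x .
\end{equation}

A typical maze thus has the same efficiency exponent as a fully paved square. Equation (\ref{tail}) also excludes any scaling law with exponent $\alpha>1/2$ and a power-law lower tail, $P(1+pL\le\epsilon x^\alpha)\le C\epsilon^{c}$. It does not determine the arithmetic mean simulated in \cite{LM}, whose exponent could be larger if the lower tail is heavier than every power.

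The exponent $1/2$ arises because a region of radius $r$ crossed about $\log r$ times already has linear distances, and such a region can be almost as large as the maze. We prove this by a breadth-first exploration. Counting its layers by harmonic measure and Cauchy--Schwarz is the method of \cite{DL,DW}. In place of the Gaussian structure we use an inequality for rewired excursions; rewiring itself is familiar from loop soups \cite{Wer}.

We begin with estimates that are uniform in $p$. Tile the lattice by square \emph{cells} of side $\ell$, the least odd integer above $M/p$, with the origin at the centre of cell $0$. From now on distances are measured in cells and time in units of $\ell$ steps. Cells are adjacent if they share a side, and $B(v,s)$ is the set of cells within distance $s$ of $v$.

The walk consists of alternately horizontal and vertical runs with independent geometric lengths $a_i$. Given these lengths, all runs but the first have independent fair signs. Put $j=p\ell t$. By Chebyshev's inequality, outside an event of probability $C/j$, the runs made along each axis by time $t$ satisfy $cj\le\sum(pa_i)^2\le Cj$ and $\sum(pa_i)^3\le Cj$. The two coordinates are then conditionally independent. By the Berry--Esseen theorem their distribution functions are within $Cj^{-1/2}$ of Gaussians, which give mass of order $Mj^{-1/2}$ to a central interval of $\ell$ sites. Fixing $M$ large, we obtain for any start and all $t\ge C$
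\begin{equation}\label{heat}
c/t\le P(\text{in cell $v$ at time $t$})\le C/t ,
\end{equation}
where the lower bound requires $v$ within $c\sqrt t$ of the start. In particular the walk is recurrent.

Donsker's theorem also holds uniformly in $p$, since the $pa_i$ have uniform exponential tails. We use three standard consequences.

(i) The exit time from $B(v,s)$, $s\ge1$, has tail at most $Ce^{-ct/s^2}$. From the centre its mean is at least $cs^2$, and for large $s$ it is unlikely to be much smaller than $s^2$.

(ii) For large $s$, a walk in $B(v,s)$ surrounds this ball before leaving $B(v,2s)$ with probability at least $c$.

(iii) A walk within distance $O(s)$ of a connected set of cells of diameter at least $s-1$ hits it in time $O(s^2)$ with probability at least $c$.

A \emph{gate} $y$ is a directed edge between two cells, and $\bar y$ is its reversal. The gates crossed form a Markov chain, in which a path and its reversal have the same probability. Hence the kernel from the $4\ell$ entrances of a cell to its $4\ell$ exits is doubly stochastic. A passage through a cell is straight, and lasts one unit of time, with probability $(1-p)^\ell\in[c,1/2]$. Otherwise we call it \emph{bent}. For every entrance $y$ and exit $y'$,
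\begin{equation}\label{bent}
c/\ell\le P(\text{bent, with exit }y'\mid y)\le C/\ell .
\end{equation}
For the lower bound, with probability at least $c$ a few runs lead to the middle of the cell and then meet the line of $y'$ at a right angle. The walk turns towards $y'$ there with probability $p/2$, and then goes straight out with probability at least $c$. This also applies to a walk started at the centre. For the upper bound, the walk must turn onto that line. Each run meets it at a right angle at most once, and a passage has a bounded mean number of runs.

Let $P_v$ be the law of the walk started at a uniform exit of $v$. Its \emph{history} lists the cells entered and which passages were bent. Given the history so far, the law $\nu$ of the current gate satisfies $\nu\le C/\ell$. This follows from (\ref{bent}) after a bent passage, and a straight passage only translates $\nu$. For a function $h\ge0$ on gates, write $h(v)$ for its mean over the exits of $v$. Then
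\begin{equation}\label{local}
h(y)\ge c\,h(v),\qquad \textstyle\sum_y\nu(y)h(y)\le C\,h(v),
\end{equation}
where $y$ ranges over entrances of $v$ at which $h$ is harmonic. The first bound follows from (\ref{bent}) and the second from double stochasticity.

The classical planar argument now gives a Harnack inequality: \emph{if $h$ is harmonic at all gates entering $B(v,3s)$, its cell means on $B(v,s)$ agree up to a factor $C$.} For bounded $s$ this follows from (\ref{local}). Otherwise take $v_0\in B(v,s)$. By optional stopping and (\ref{local}), the cells with $h\ge c\,h(v_0)$ connect $v_0$ to the outside of $B(v,2s)$. By (ii), a walk from any other cell of $B(v,s)$ meets them before leaving $B(v,2s)$ with probability at least $c$. Optional stopping again proves the claim.

Two logarithmic bounds follow. Let $|b|=r$ and $1\le s\le r/4$. Let $K\subset B(0,s)$ be connected, contain $0$, and reach distance $s-1$. If $G_K(z,b)$ is the mean number of entrances into $b$ from gate $z$ before hitting $K$, then
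\begin{equation}\label{green}
G_K(z,b)\le C\log(r/s)
\end{equation}
whenever $z$ enters a cell at distance at least $s$ from $b$, and for every $z$ if $s=1$.

To see this, consider a trial of duration $Cr^4/s^2$. By (\ref{heat}), its mean time in any ball of radius $s$ is at most $Cs^2\log(r/s)$, from any start. From a start in $B(b,s)$, the mean time of its first half in $B(0,s)$ is at least $cs^2\log(r/s)$. So the trial reaches $B(0,s)$, and by (iii) hits $K$, with probability at least $c$. Repeating trials, the mean time in $B(b,s)$ before hitting $K$ is at most $Cs^2\log(r/s)$. The same bound holds for entrances, since a passage has mean duration at least $c$. By reversal, $G_K(z,v)=4\ell\,h(v)$, where $h$ is the mean number of crossings of $\bar z$. The Harnack inequality near $b$ gives (\ref{green}).

Next, for $2D\le|v|\le3D$, with $D$ and $R/D$ large,
\begin{equation}\label{escape}
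P_v\bigl(\text{leave $B(0,R)$ before $B(0,D)$ is hit}\bigr)\le\frac C{\log(R/D)} .
\end{equation}
Call this probability $\eta$. By Harnack and (\ref{local}), it is at least $c\eta$ from every gate entering that ring. By (i), a walk from cell $0$ then spends mean time at most $CD^2/\eta$ in $B(0,D)$ before leaving $B(0,R)$. By (\ref{heat}) its mean time there up to time $DR$ is at least $cD^2\log(R/D)$. By (i) and (\ref{heat}), only a small fraction of this comes after leaving $B(0,R)$. This proves (\ref{escape}).

We come to the rewiring inequality. Let finitely many \emph{ends} be grouped in pairs, and let $g\ge0$ be a symmetric function of two ends. A \emph{tour} is a perfect matching of the ends by \emph{links} which, together with the pairs, form one cycle. Choose a tour with probability proportional to the product of $g$ over its links.

\emph{Lemma. If $|\phi(y)\phi(y')|\le g(y,y')$ for all ends, then}
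\begin{equation}\label{switch}
\Bigl\langle\sum_{\rm links}\frac{\phi(y)\phi(y')}{g(y,y')}\Bigr\rangle\ge-2 .
\end{equation}

Mark each link independently with probability $|\phi(y)\phi(y')|/g(y,y')$. The left side is the mean, summed over marked links, of the product of the signs of $\phi$ at their ends. Deleting the $k$ marked links leaves $k$ paths. The marked links contribute to the weight the product of $|\phi|$ over the $2k$ free ends, however these are matched. Given the paths, all ways of closing them into one cycle are therefore equally likely. For $k\le1$ the sum is at least $-1$. For $k\ge2$, two ends of different paths are linked with probability $1/(2k-2)$. If $s_i\in[-2,2]$ is the sum of the two signs on path $i$, the conditional mean is
\[
\frac{\sum_{i<j}s_is_j}{2(k-1)}=\frac{(\sum s_i)^2-\sum s_i^2}{4(k-1)}\ge-\frac k{k-1}\ge-2 .
\]
This proves the Lemma.

Call a cell \emph{ringed} if the walk draws a directed rectangular circuit around it, between the concentric squares of sides $3$ and $4$. The circuits of adjacent cells intersect, and each has at most $16\ell$ steps. Call $b$ \emph{reached} if a chain of at most $\lambda|b|$ adjacent ringed cells leads from $0$ to a neighbour of $b$. The last circuit then surrounds $b$, and any two sites on these circuits are joined, both ways, in at most $16\ell\lambda|b|$ steps.

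\emph{Proposition. There are constants $\lambda,\kappa$ with the following property. Stop the walk with law $P_0$ at its $m$-th entrance into cell $0$. If $r=|b|\ge\kappa$ and $m\ge\kappa\log r$, then $b$ is reached with probability at least $0.9$.}

We take $\kappa\ge\lambda$, so that $\log(\lambda r)\le2\log r$ and the constants in this proof do not depend on $\lambda$ or $\kappa$. Let $n(v)$ count the entrances into $v$, and $n^*$ the bent passages through $b$. Counting measure on gates is invariant. Each of the $m$ excursions from $0$ therefore starts uniformly and enters $v$ once on average. By (\ref{green}) with $s=1$, the second moment of this number is at most $C\log(2+|v|)$. By (\ref{bent}), a passage through $0$ contracts mean-zero functions in $L^2$ by a factor $1-c$, so correlations between excursions decay geometrically. Hence $\langle n^*\rangle\ge m/2$ and
\begin{equation}\label{var}
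{\rm Var}\,n^*\le Cm\log r,\qquad\langle n(v)^2\rangle\le Cm^2
\end{equation}
for $|v|\le\lambda r$.

Call $v$ \emph{open} if $n(v)\ge\varepsilon m$, for a small constant $\varepsilon$. Put $A_0=\{0\}$, and obtain $A_{k+1}$ by adding all neighbours of the open cells of $A_k$. A gate is \emph{visible} if it enters or leaves a cell of $A_k$. Let $\mathcal F_k$ record $A_k$, the first and last gates of the walk, and the number of crossings of each visible edge, with direction and order forgotten. These counts determine $n$ on $A_k$, and hence the exploration so far.

Condition on $\mathcal F_k$, with $A=A_k$ not containing $b$. For visible $y,y'$, let $g(y,y')$ be the probability that the next visible gate after $\bar y$ is $y'$. It is symmetric by reversal. The sequence $y_0,\dots,y_J$ of visible gates has weight $\prod g(\bar y_{i-1},y_i)$. Any reordering and reorientation of $y_1,\dots,y_{J-1}$ with positive weight gives the same $\mathcal F_k$. It also obeys the stopping rule, because exits and entrances of cell $0$ alternate. The sequence is therefore a random tour, with pairs $\{y_i,\bar y_i\}$ for $0<i<J$ and $\{y_J,\bar y_0\}$; labelling repeated crossings only multiplies all weights by a constant. Define the quadratic form
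\[
Q(\phi)=\ell\,\Bigl\langle\sum_{\rm links}\frac{\phi(y)\phi(y')}{g(y,y')}\Bigm|\mathcal F_k\Bigr\rangle .
\]

For $v\notin A$, let $f_v(y)$ be the $P_v$-probability of first entering $A$ through $y$. By reversal, $4\ell f_v(y)$ is the mean number of entrances into $v$ from $\bar y$, itself included, before the next visible gate. Given the tour, its links are filled by independent conditioned walks. So (\ref{bent}) gives
\begin{equation}\label{lower}
\langle n^*\mid\mathcal F_k\rangle\le C\,Q(f_b).
\end{equation}

To bound $Q(f_b)$ from above, let $D\ge10$ be minimal with $A\subset B(0,D)$. Let $\Gamma(v)$ be the ball about $v$ of radius ${\rm dist}(v,A)/10$. By Harnack, the functions $f_{v'}$ with $v'\in\Gamma(v)$ are comparable to $f_v$. All $f_v$ with $|v|\ge2D$ are also comparable, by Harnack on the ring $2D\le|v|\le3D$, recurrence and (\ref{local}). By (iii), the mean time spent within distance $s$ of $A$ before hitting it is at most $Cs^2$, for $1\le s\le CD$. These facts imply
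\begin{equation}\label{threeG}
\ell f_v(y)f_v(y')\le C\,g(y,y').
\end{equation}
Indeed, we may assume $|v|\le4D$. Let $\pi$ be the probability of entering $\Gamma(v)$ from $\bar y$ before the next visible gate. Summing entrances over $\Gamma(v)$ gives $|\Gamma(v)|\,\ell f_v(y)\le C|\Gamma(v)|\,\pi$, while (\ref{bent}) gives $g(y,y')\ge c\pi f_v(y')$.

Now run an independent test walk with law $P_b$, in stages, until it enters $A$. A stage begun in a cell $v$ with $|v|\le4D$ ends on leaving $\Gamma(v)$. Any other stage ends on entering $B(0,3D)$. Apart from the first, a stage of the former kind begun at distance about $s$ from $A$ has mean duration at least $cs^2$. The mean number of such stages is thus bounded for each dyadic $s$, and the mean number of all stages is at most $C\log D$.

Let $\phi_i$ be the conditional law of the final gate given the history after $i$ stages. This is a bounded martingale with $\phi_0=f_b$. If stage $i+1$ begins in $v$, then $\phi_i$ and $\phi_{i+1}$ are both at most $Cf_v$, by (\ref{local}) and the comparisons above. By (\ref{threeG}) and the Lemma, $Q(\phi_{i+1}-\phi_i)\ge-C$. The final $\phi$ is carried by entrances of a single cell $u\in A$, so (\ref{threeG}) gives $Q(\phi)\le Cn(u)$. Martingale increments are orthogonal for any quadratic form. Therefore
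\begin{equation}\label{upper}
Q(f_b)\le C\sum_{u\in A_k}w_k(u)\,n(u)+C\log D ,
\end{equation}
where $w_k(u)$ is the $P_b$-probability of first entering $A_k$ at $u$.

By Doob's inequality and (\ref{var}), the left side of (\ref{lower}) exceeds $m/4$ for all $k$, except with probability $C/\kappa$. A cell with $w_k(u)>0$ has an unexplored neighbour, so it is either not open or new at round $k$. Choose $\varepsilon$ small and $\kappa$ large. Outside the exceptional event, (\ref{lower}) and (\ref{upper}) give
\begin{equation}\label{layer}
\sum_{u\in A_k\setminus A_{k-1}}w_k(u)\,n(u)\ge cm
\end{equation}
for every $1\le k\le\lambda r$ with $b\notin A_k$.

Write $w(u)=w_k(u)$ for a cell added in such a round, and $w(u)=0$ otherwise. Put $\delta(u)=\min(|u|,|u-b|)$. For some $0<\gamma<1$, every realization satisfies
\begin{equation}\label{cap}
\sum_{\delta(u)\ge s}w(u)^2\le
\begin{cases}C\log(r/s),&1\le s\le r/4,\\ C(r/s)^{2\gamma},&s\ge r/4 .\end{cases}
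\end{equation}
To prove this, take two test walks that first enter $A_k$ at $u$, reverse the second, and join them through $u$ using (\ref{bent}). This bounds $w(u)^2$ by $C$ times the mean number, under $P_b$, of entrances into $b$ preceded by exactly one passage through $A_k$, made at $u$. No entrance is counted for two different cells $u$, because the sets $A_k$ increase.

Let $K_s$ be the first $A_k$ to reach distance $s-1$. If $\delta(u)\ge s$, the entrances counted for $u$ occur after reaching distance $s$ from $b$ and before hitting $K_s$. So (\ref{green}) gives the first bound, and also the second for $s\le8r$. For larger $s$ the test walk must first cross about $\log_2(s/r)$ dyadic annuli without meeting $K_s$, which crosses all of them. By (ii) this has probability at most $C(r/s)^{2\gamma}$. Its later entrances into $b$ have bounded mean, by (\ref{green}) for $K_{r/4}$. This proves (\ref{cap}).

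There are at most $Cs^2$ cells with $s\le\delta(u)<2s$. Cauchy--Schwarz on each dyadic range, with (\ref{var}) and (\ref{cap}), yields
\[
\Bigl\langle\sum_u w(u)\,n(u)\Bigr\rangle\le Cmr\lambda^{1-\gamma}.
\]
If $b$ is unexplored after $\lfloor\lambda r\rfloor$ rounds, (\ref{layer}) makes this sum at least $cm\lambda r$. By Markov's inequality, that event has probability at most $C\lambda^{-\gamma}+C/\kappa$. Otherwise a chain of at most $\lambda r$ open cells leads from $0$ to a neighbour of $b$.

After each entrance into a cell, the walk rings it within $C$ gate crossings with probability at least $c$. An open cell offers at least $c\varepsilon m$ disjoint complete attempts. So all open cells of $B(0,\lambda r)$ are ringed, except with probability $Cr^4e^{-c\varepsilon m}$. Choosing $\lambda$ and then $\kappa$ large proves the Proposition.

It remains to fit these excursions into $N$ steps. Put $T=N/\ell$, which is comparable to $x$, and
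\[
r=\sqrt T\,e^{-\sqrt{\log T}},\quad D=3\lambda r,\quad R=\sqrt{T/\log T}.
\]
Take $m=\lceil\kappa\log2r\rceil$. Let $\Omega$ be the event that at least half of the cells with $r\le|b|\le2r$ are reached. It has probability at least $0.8$, and it depends only on the stopped trajectory inside $B(0,D)$.

An \emph{outer stretch} begins with the first bent passage outside $B(0,2D)$ after a visit to $B(0,D)$, and ends on returning to $B(0,D)$. A trip from $B(0,D)$ to the outside of $B(0,2D)$ takes mean time at least $cD^2$. The stopped walk spends mean time at most $CmD^2$ in $B(0,2D)$. Hence the mean number of outer stretches is at most $Cm$. A straight run across $D/2$ cells has probability at most $e^{-cD}$. With probability at least $1/2$, then, $\Omega$ holds, there are at most $Cm$ outer stretches, and all of them begin in $B(0,3D)$.

Condition on the rest of the trajectory. The outer stretches are independent, each conditioned on its final gate $y$. By (\ref{bent}), each leaves its first cell with a law comparable to the uniform one. Moreover, the probabilities $f_v(y)$ for the set $B(0,D)$ are comparable for all $|v|\ge2D$. By (\ref{local}), conditioning on $y$ therefore changes the bound (\ref{escape}) only by a constant factor. So $\Omega$ holds and the stopped walk stays in $B(0,R)$ with probability at least
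\begin{equation}\label{cost}
\tfrac12\Bigl(1-\frac C{\log(R/D)}\Bigr)^{Cm}\ge e^{-C\sqrt{\log T}} .
\end{equation}
Starting from the origin, in any direction, costs a constant factor by (\ref{bent}). By (i), staying in $B(0,R)$ for time $T/2$ has probability at most $CT^{-c}$, which is negligible in comparison. Thus, with probability at least $e^{-C\sqrt{\log T}}$, the event $\Omega$ holds and the $m$-th entrance occurs by time $T/2$.

By (\ref{heat}), $X_N$ then lies in a reached cell with conditional probability at least $cr^2/T$. By (i), except with probability $Ce^{-cr}$, the walk travels more than ten cells during each of its first and last $r$ units of time. It then crosses the circuit around cell $0$ within its first $\ell r$ steps, and the circuit around the final cell within its last $\ell r$ steps. Hence $L\le C\ell r\le\sqrt{N/p}$, which proves (\ref{tail}).

The upper bound in (\ref{mom}) follows at once. For the lower bound, $L\ge|X_N|$ and (\ref{heat}) give
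\[
\bigl\langle(1+pL)^{-q}\bigr\rangle\le CT^{-q/2}+\frac CT\sum_{|v|\le\sqrt T}(1+|v|)^{-q},
\]
which is at most $C_qT^{-q/2}$. The same estimate for each pair $i,j$ gives $\langle\mathcal E\rangle\le Cx^{-1/2}$, and Markov's inequality gives the upper bound in (\ref{eff}).

Finally, cut the walk into $\lceil e^{C'\sqrt{\log x}}\rceil$ consecutive pieces of equal length, discarding any remainder, with $C'$ large. By (\ref{cost}) and the Markov property, with probability tending to one some piece completes its own event $\Omega$, at a radius $r\ge x^{1/2}e^{-C\sqrt{\log x}}$. Its chains contain at least $cr^2$ circuits. Each has at least $\ell$ sites, and a site lies on boundedly many of them. This gives $c\ell r^2$ visited sites at mutual distance at most $C\ell r$ steps. Therefore $\mathcal E\ge cr^3/x^2$, which is the lower bound in (\ref{eff}).

\end{document}
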